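\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matR}{\mathbb{R}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\matK}{\mathbb{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Counting symplectic hyperbolic four-manifolds]{Symplectic hyperbolic four-manifolds \\ and their commensurability classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the closed hyperbolic 4-manifolds that admit a symplectic form and have Euler characteristic at most $n$ fall into $n^{\Theta(n)}$ commensurability classes. This is the growth type of all closed hyperbolic 4-manifolds. Our examples are non-arithmetic and symplectic for both orientations. They are assembled from copies of one block, which is a branched covering of a surface bundle.
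\end{abstract}

\maketitle

A conjecture of LeBrun \cite{LeB} predicts that the Seiberg--Witten invariants of a closed hyperbolic four-manifold vanish. By the work of Taubes \cite{Tau}, this would prevent such a manifold from being symplectic. Vanishing is known for some families \cite{AL, BFS}. In the opposite direction, Stover \cite{Sto} put a hyperbolic orbifold structure on $\mathbb{CP}^2$, and Choi \cite{Cho} examined symplectic forms on manifolds obtained by colouring four-dimensional polyhedra. The result closest to ours is due to Lin and Martelli \cite{LM}: infinitely many closed symplectic four-manifolds underlie a hyperbolic \emph{$\pi$-orbifold}, that is, an orbifold which is singular along a surface with cone angle $\pi$. Their orbifolds have non-empty singular set. They all cover the right-angled $120$-cell, so they lie in a single commensurability class.

Here we remove the singular set, and we obtain as many commensurability classes as one could hope for.

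\begin{thm}
There are constants $0<a<b$ such that, for all large $n$, the number of commensurability classes of closed hyperbolic four-manifolds that admit a symplectic form and have Euler characteristic at most $n$ lies between $n^{an}$ and $n^{bn}$. The lower bound is attained by non-arithmetic manifolds that are symplectic for both orientations.
\end{thm}

The upper bound holds for the number of \emph{all} closed hyperbolic four-manifolds with $\chi\leq n$, by Burger, Gelander, Lubotzky and Mozes \cite{BGLM}, because the volume is $4\pi^2\chi/3$. So the content of the Theorem is the lower bound, whose growth type is optimal. Without the symplectic condition this lower bound is due to Gelander and Levit \cite{GL}, who extended work of Gromov and Piatetski-Shapiro \cite{GPS} and Raimbault \cite{Rai}.

A closed oriented hyperbolic four-manifold has signature zero, hence $b^+\geq\chi/2-1$. By \cite{Tau}, a closed symplectic four-manifold with $b^+\geq 2$ has a Seiberg--Witten invariant equal to $\pm1$. Therefore LeBrun's conjecture fails, for both orientations, in superexponentially many commensurability classes.

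On the hyperbolic side, we replace the $120$-cell with a right-angled manifold with corners homeomorphic to $Y\times[0,1]$, where $Y$ is a fibred hyperbolic three-manifold. Reflecting in its upper facets gives a block $N$ whose geodesic boundary consists of copies of $Y$. The fibre of $Y$ covers a sphere with four cone points. The symmetries of this sphere yield an isometry $\tau$ of $Y$ that is compatible with the symplectic structure of $N$ but not with its arithmetic. Gluing blocks sometimes by the identity and sometimes by $\tau$ produces the many commensurability classes.

On the symplectic side, we borrow from \cite{LM} the idea of merging facets to obtain a branched covering with Lagrangian ramification locus. The obstacle met in \cite{LM} is the presence of triple points, modelled on the quotient of $\matR^3$ by the Klein group. Near these points the pulled-back form is the self-dual form on $\matR^3\times S^1$ associated with the harmonic function $xyz$. We use the fact that $xyz$ has small harmonic perturbations \emph{without critical points}, which are not invariant under the Klein group. Choosing them coherently amounts to a linear system over $\matZ/2\matZ$, which we solve in a finite covering.

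\begin{remark}
We do not know whether every closed hyperbolic four-manifold has a symplectic finite covering, and our construction says nothing about dimensions above four.
\end{remark}

\textit{Organization of the paper.} Section \ref{layers} describes a triangulation of $\matH^3$ with a height function, and finds $\tau$. In Section \ref{block} we solve the linear system and build $N$. Section \ref{symplectic} makes $N$ symplectic, and Section \ref{count} counts commensurability classes.

\section{A layered triangulation of $\matH^3$}\label{layers}

\subsection{The cubulation}
Let $\phi=(1+\sqrt5)/2$ and $\matK=\mathbb{Q}(\sqrt5)$. Tessellate the hyperboloid $\matH^3\subset\matR^{3,1}$ by regular right-angled dodecahedra, and let $\mathcal C$ be the dual tessellation into regular cubes. Its vertices are the centres of the dodecahedra, and their links are regular icosahedra. We paint the vertices white and black so that adjacent ones have different colours.

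If two vertices of a cube are $j$ edges apart, then
\begin{equation}\label{distances}
\cosh\dist=1+j\phi=\phi^2,\ \phi^3,\ \phi^4-1\qquad\text{for } j=1,2,3.
\end{equation}
Indeed, coordinates centred at the cube give $1+jm$ for some $m$. The angle of a square then has cosine $m/(m+2)$, and this must equal $1/\sqrt5$.

Any two distinct non-adjacent vertices $u,v$ satisfy $\cosh\dist(u,v)\geq\phi^3$. To see this, reflect $v$ in a face of its dodecahedron whose plane separates it from $u$. This moves $v$ to an adjacent vertex closer to $u$, and we repeat until $v$ is two edges away from $u$.

A vertex and its twelve neighbours have mutual scalar products in $\matK$. Their $\matK$-span $E_0$ is therefore a $\matK$-form of $\matR^{3,1}$. It is preserved by the reflections in the faces of the dodecahedron, so it contains all the vertices and is preserved by every symmetry of $\mathcal C$.

\subsection{Labels and heights}
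We label the faces of a dodecahedron $a_i,b_i,c_i,d_i$, with $i\in\matZ/3\matZ$, so that shifting the indices is a rotation of order three. We pair the faces as follows.
\begin{equation}\label{table}
\begin{array}{c|c|c}
\text{pairing}&\text{adjacent faces, in cyclic order}&\text{their images}\\ \hline
a_0\to d_0& a_1,\ b_0,\ c_0,\ b_2,\ a_2& c_1,\ d_1,\ d_2,\ c_0,\ b_0\\
b_0\to b_0& a_0,\ a_1,\ c_1,\ d_0,\ c_0& c_1,\ a_1,\ a_0,\ c_0,\ d_0\\
c_0\to c_0& a_0,\ b_0,\ d_0,\ d_2,\ b_2& b_2,\ d_2,\ d_0,\ b_0,\ a_0
\end{array}
\end{equation}
The other pairings are obtained by shifting indices and taking inverses. The table also records which faces are adjacent.

The pairings carry a labelling from a dodecahedron to each adjacent one. For instance, the face $a_0$ is labelled $d_0$ from the other side, and its edge $a_0\cap a_1$ is labelled $d_0\cap c_1$. We write $vx$ for the vertex reached from $v$ by crossing the face with label $x$.

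\begin{lemma}
A labelling of one dodecahedron extends in this way to all of them. There is an integer-valued \emph{height} function $\ell$ on the vertices with
$$\ell(va_i)=\ell(v)+1,\qquad \ell(vb_i)=\ell(vc_i)=\ell(v),\qquad \ell(vd_i)=\ell(v)-1.$$
\end{lemma}
\begin{proof}
Since $\matH^3$ is simply connected, it suffices to go around an edge. Let $(x,y;z)$ denote the edge $x\cap y$ with its endpoint on $z$, where $x$ is the next face to be crossed. The table gives
\begin{align*}
&(b_0,a_0;c_0)\to(c_1,b_0;d_0)\to(a_1,c_1;b_1)\to(d_0,d_1;d_2)\to(b_0,a_0;c_0),\\
&(c_0,b_0;a_0)\to(d_2,c_0;b_2)\to(a_0,a_2;a_1)\to(b_0,d_0;c_1)\to(c_0,b_0;a_0),\\
&(b_0,a_1;a_0)\to(a_1,b_0;c_1)\to(c_1,d_1;d_0)\to(d_1,c_1;b_1)\to(b_0,a_1;a_0).
\end{align*}
Up to shifts, every edge occurs here. In each case the labelling is restored after four steps, and the total change in height is zero.
\end{proof}

Let $\Lambda$ be the group of symmetries of $\mathcal C$ that preserve the labels up to a global shift of the indices. An element of $\Lambda$ is specified by the image of one vertex and by its shift, and both can be chosen freely. So $\Lambda$ is transitive on the vertices, with stabilisers of order three. Each $g\in\Lambda$ changes all heights by the same integer $\ell(g)$.

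Two adjacent labels $x,y$ span a square of $\mathcal C$ at $v$, whose fourth vertex we denote by $v[x,y]$. We read the following from \eqref{table}, sorted by the change in height.
\begin{equation}\label{squares}
\begin{array}{r|ll}
+1& [a_0,a_1]=a_0c_1=a_1b_1 & [a_1,b_0]=a_1c_1=b_0a_1\\
  & [b_0,c_1]=b_0a_0=c_1a_1 & \\ \hline
0 & [a_0,b_0]=a_0d_1=b_0c_1 & [a_1,c_1]=a_1d_0=c_1b_0\\
  & [b_0,d_0]=b_0c_0=d_0a_2 & [c_1,d_0]=c_1b_1=d_0a_1\\ \hline
-1& [b_0,c_0]=b_0d_0 & [c_0,d_0]=c_0d_0\\
  & [d_0,d_1]=d_0b_0 &
\end{array}
\end{equation}

\subsection{The triangulation}
Cut each cube into five tetrahedra: one spanned by the black vertices, and one at each white corner. This gives a triangulation $\tilde T$ of $\matH^3$. The link of a white vertex is an icosahedron. The link of a black vertex is an icosahedron with each triangle cut into four, the midpoint of the edge $xy$ being $[x,y]$. So an edge of $\tilde T$ has valence $5$ if it has a white end, and valence $6$ otherwise. By \eqref{squares}, the heights of its ends differ by at most one.

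We call a simplex \emph{level} if all its vertices have the same height.

\begin{lemma}\label{links}
In the link of any vertex $v$, the full subcomplex on the vertices of height $\ell(v)$ is a cycle. It separates the higher vertices from the lower ones, and these are equal in number. The level triangles of $\tilde T$ are
\begin{equation}\label{triangles}
\begin{gathered}
\{w,wb_i,wc_{i+1}\},\qquad \{w,wb_i,wc_i\},\\
\{wa_0,wa_1,wa_2\},\qquad \{wd_0,wd_1,wd_2\},
\end{gathered}
\end{equation}
where $w$ is white. Every level edge is a side of a triangle in the first row.
\end{lemma}
\begin{proof}
If $v$ is white we get the hexagon formed by the $b_i$ and $c_i$, with the $a_i$ on one side and the $d_i$ on the other.

Suppose that $v$ is black. The only triangles of the icosahedron with more than one side in the middle part of \eqref{squares} are $a_ib_ic_i$ and $b_ic_{i+1}d_i$, and they have two. So we get the cycle of length $18$
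$$b_0,\ [b_0,d_0],\ [c_1,d_0],\ c_1,\ [a_1,c_1],\ [a_1,b_1],\ b_1,\ \ldots$$
There are $12$ higher and $12$ lower vertices. Since the cycle is a full subcomplex, the vertices on either side of it span a connected graph. No edge joins a higher vertex to a lower one, so the cycle separates them. The last two assertions are read from the two cycles and \eqref{squares}.
\end{proof}

Thus the vertices of height $k$ span a triangulated surface $\tilde F_k$. Let $\tilde G_k\subset\tilde F_k$ be the dual trivalent graph, and $P_v\subset \tilde F_k$ the polygon dual to $v$. In the three-cell dual to $v$, the faces dual to level edges form an annulus that separates an upper disc from a lower disc. We regard this cell as a prism $P_v\times[k-\frac12,k+\frac12]$. The prisms of height $k$ fill $\tilde F_k\times[k-\frac12,k+\frac12]$, and the top of this layer is the bottom of the next. Hence $\matH^3\cong\tilde F_0\times\matR$, and $\tilde F_0$ is a plane. (This is a variant of the Morse theory of \cite{BB}.)

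A tetrahedron with two vertices at height $k$ and two at height $k+1$ will be called a \emph{node}. On the surface between two layers, the graphs $\tilde G_k$ and $\tilde G_{k+1}$ meet exactly at the points dual to the nodes, where they cross. The complementary regions are dual to the edges joining the two heights.

\subsection{The fibre}
Let $\Lambda_0<\Lambda$ be the subgroup that preserves the colours, and let $\Phi$ be the kernel of the surjection $\ell\colon\Lambda_0\to\matZ$. Fix a white vertex $o$ of height $0$. We define three elements of $\Phi$:
\begin{itemize}
\item $A$ fixes $o$ and has shift $1$;
\item $B'$ fixes $ob_0$ and has shift $-1$;
\item $C$ sends $o$ to $oc_1b_0$ and has shift $0$.
\end{itemize}
By \eqref{squares}, the element $A'=CA^{-1}$ fixes $oa_1$, and $B=CB'^{-1}$ fixes $ob_0a_0$. So $A,A',B,B'$ are rotations of order three.

\begin{lemma}\label{fibre}
The orbifold $\tilde F_0/\Phi$ is a sphere with four cone points of order three, and
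$$\Phi=\langle A,A',B,B'\mid A^3=A'^3=B^3=B'^3=1,\ A'A=BB'\rangle.$$
In particular $\Phi$ preserves the orientations of $\matH^3$ and of each $\tilde F_k$.
\end{lemma}
\begin{proof}
There are two $\Phi$-orbits of vertices in $\tilde F_0$, with valences $6$ and $18$. So the orbifold Euler characteristic is
$$\tfrac13\big(1-\tfrac66\big)+\tfrac13\big(1-\tfrac{18}6\big)=-\tfrac23.$$
The two vertices and the centres of the two kinds of triangles in the second row of \eqref{triangles} give four distinct cone points of order three. A closed orbifold with four such points has Euler characteristic at most $-\frac23$, with equality only for a sphere with no other singular point.

The edges of $\tilde F_0$ with a white end form a connected graph. The translates of $\{o,ob_0\}$ and $\{o,oc_1\}$ under $\langle A,B',C\rangle$ include all the edges of this graph at $o$ and at $ob_0$, hence they exhaust it. So $A,B',C$ generate $\Phi$. The group presented in the statement therefore surjects onto $\Phi$, and it is abstractly isomorphic to $\Phi$ by the first part. Since $\Phi$ is finitely generated and residually finite, it is Hopfian, and the surjection is an isomorphism.
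\end{proof}

\subsection{A hidden symmetry}
The group $\mathrm{Out}(\Phi)$ is the extended mapping class group of a sphere with four marked points \cite{MH}. This has a normal subgroup $(\matZ/2\matZ)^2$ of orientation-preserving classes, which permutes the marked points transitively \cite[Section 2.2.5]{FM}. Let $\hat\Phi$ be its preimage in $\mathrm{Aut}(\Phi)$. It contains $\Phi$ with index four.

Pick $g\in\Lambda_0$ with $\ell(g)=1$. Since $\hat\Phi$ is normal in $\mathrm{Aut}(\Phi)$, we can form
$$\hat\Lambda=\hat\Phi\rtimes\langle g\rangle\ \supset\ \Phi\rtimes\langle g\rangle=\Lambda_0.$$
We extend $\ell$ to $\hat\Lambda$, with kernel $\hat\Phi$. The action of $\Lambda_0$ on $\matH^3$ extends to an isometric action of $\hat\Lambda$, by Mostow rigidity applied to a torsion-free normal subgroup of $\hat\Lambda$ that has finite index in $\Lambda_0$.

\begin{prop}\label{hidden}
There is $\tau\in\hat\Phi$ with $\tau(E_0)\neq E_0$.
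\end{prop}
\begin{proof}
The subgroups of order three of $\Phi$ are all conjugate in $\hat\Phi$. So there is $\tau\in\hat\Phi$ such that $h=\tau g$ normalises $\langle A\rangle$.

The axis of $A$ contains the diagonal from $o$ to $o'=oa_0b_0a_0$ in the cube spanned by $a_0,a_1,a_2$. Let $2R$ be its length. An element $h'\in\Lambda$ sending $o$ to $o'$ normalises their common stabiliser $\langle A\rangle$. As $\ell(h')=2$, it has infinite order, so it translates the axis by $2R$.

The normaliser of $\langle A\rangle$ in $\hat\Lambda$ acts properly on the axis, hence is virtually cyclic. It contains $h$ and $h'^2$, with $\ell(h)=1$ and $\ell(h'^2)=4$. It follows that $h$ translates the axis by $R$. By \eqref{distances},
$$-\langle o,h(o)\rangle=\cosh R=\phi^2/\sqrt2\notin\matK.$$
So $h$ does not preserve $E_0$, while $g$ does.
\end{proof}

We fix such a $\tau$ for the rest of the paper.

\section{The construction of $N$}\label{block}

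\subsection{Stacks}\label{stacks}
We first locate the nodes. For a white vertex $w$, let $Z(w,i)$ be the cube spanned at $w$ by $a_i,a_{i+1},b_i$. We describe the case $i=0$; the others follow by shifting. Set $w'=wa_0c_1$. By \eqref{squares}, the vertices of $Z(w,0)$ are
$$
\begin{array}{lllll}
\text{at height }\ell(w):& w,& q=wb_0,& wb_0c_1,& p=wb_0c_1b_0,\\
\text{at height }\ell(w)+1:& r=w'c_1,& w',& s=w'b_1,& w''=w'b_1c_1.
\end{array}
$$
Here $r=wa_0$ and $s=wa_1$. The vertex $w$ is opposite to $p$, and $w''$ is opposite to $r$. The cube contains three nodes,
\begin{equation}\label{nodes}
(p,q,r,s),\qquad (q,w,r,s),\qquad (p,q,s,w'').
\end{equation}
With these orderings they have the same orientation. Indeed, each of the last two is obtained from the first by moving one vertex across the opposite face and then transposing two vertices.

Every level edge is one of $pq,qw,rs,sw''$ for exactly one cube $Z(w,i)$. By Lemma \ref{links}, the number of nodes containing a level edge is its valence minus four. This is $2,1,2,1$ for the four edges, so \eqref{nodes} accounts for all the nodes of $\tilde T$.

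Replacing $w$ with $wc_1b_0$ replaces $w'$ with $w'b_1c_1$. We call the sequence of cubes $Z(w(c_1b_0)^j,0)$, $j\in\matZ$, a \emph{stack} of index $0$. In general, the vertices of a stack $S$ of index $i$ form two infinite paths:
\begin{itemize}
\item a lower path $S^-$, whose edges are labelled alternately $b_i$ and $c_{i+1}$;
\item an upper path $S^+$, whose edges are labelled alternately $b_{i+1}$ and $c_{i+1}$.
\end{itemize}
The \emph{lower edges} and \emph{upper edges} of $S$ are the oriented level edges
\begin{equation}\label{reference}
\begin{array}{lll}
ub_i\to u,& ub_i\to uc_{i+1}&\text{for white }u\in S^-,\\
uc_{i+1}\to u,& uc_{i+1}\to ub_{i+1}&\text{for white }u\in S^+,
\end{array}
\end{equation}
respectively. They are the edges $q\to w$, $p\to q$, $s\to w''$, $r\to s$ of its cubes. So each level edge belongs to exactly one stack, and each node is spanned by a lower and an upper edge of the same stack.

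\subsection{A linear system}
Let $\mathcal S$ be the set of stacks between heights $0$ and $1$. A vertex of height $0$ or $1$ lies on three of them, one of each index. We call these its \emph{triple}. Given $\delta_0,\delta_1\in\matZ/2\matZ$, we look for functions $m\colon\mathcal S\to\matZ/2\matZ$ such that, for $j=0,1$,
\begin{equation}\label{system}
\sum_{S\ni w}m(S)=\delta_j\qquad\text{for every white vertex $w$ of height $j$}.
\end{equation}
A solution is \emph{periodic} if it is invariant under a finite-index subgroup of $\Phi$.

\begin{lemma}\label{periodic}
Either of the following partial assignments extends to a periodic solution of \eqref{system}:
\begin{enumerate}
\item any values on the triple of one white vertex that satisfy its equation;
\item any values on the triple $S_0,S_1,S_2$ of one black vertex and on three more stacks $S_0',S_1',S_2'$, where $S_i'\neq S_i$ shares with $S_i$ a white vertex at the height of that black vertex.
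\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{fibre} we have
$$\Phi=\Phi_0*_{\langle C\rangle}\Phi_1,\qquad \Phi_0=\langle A\rangle*\langle A'\rangle,\qquad \Phi_1=\langle B\rangle*\langle B'\rangle.$$
The group $\Phi$ is transitive on $\mathcal S$, and the stack $S$ containing $Z(o,0)$ has stabiliser $\langle C\rangle$. So $\mathcal S$ is the set of edges of the Bass--Serre tree, whose vertices have type $0$ or $1$. The stack $S$ contains $o$, $oa_1$, $ob_0a_0$ and $ob_0$. Their triples are the orbits of $S$ under $A$, $A'$, $B$ and $B'$. Hence the triple of a white vertex of height $j$ meets at a vertex of the tree of type $j$, and that of a black vertex of height $j$ meets at one of type $1-j$.

Paint the faces of an octahedron alternately white and black, and let $\mathfrak A_4$ be the group of rotations preserving the colours. Map $\Phi_0$ onto $\mathfrak A_4$ by sending $A$ and $A'$ to rotations about adjacent white and black faces, in such a way that $C$ goes to the half-turn about a common vertex. Do the same with $B$ and $B'$. We get a surjection
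$$\Phi\longrightarrow\bar\Phi=\mathfrak A_4*_{\matZ/2\matZ}\mathfrak A_4$$
and an equivariant map from $\mathcal S$ to the edges of the six-valent tree $\mathcal T$ of $\bar\Phi$. The six edges at a vertex of $\mathcal T$ are the vertices of an octahedron. Each triple is sent bijectively to a face of its own colour in one of these octahedra.

A \emph{local solution} at a vertex of $\mathcal T$ of type $j$ is a function on the six edges with sum $\delta_j$ on each white face. Arbitrary values on a black face extend to a unique local solution: the three adjacent white faces determine the other three values, and the fourth equation is the sum of these three. So there are eight local solutions, and each edge takes each value in four of them. Moreover, any two vertices of a white face lie in a black face, so their values can be prescribed freely.

It follows that our partial assignment is induced by compatible local solutions on a finite subtree $\mathcal T_0\subset\mathcal T$. This is a single vertex in case (1), and a vertex with three of its neighbours in case (2).

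We close up by a matching argument, in the spirit of \cite{Lei}. Let $\mathcal G$ be the finite quotient of $\mathcal T$ by a free subgroup of finite index in $\bar\Phi$. Take the same large number of copies of each pair consisting of a vertex of $\mathcal G$ and a local solution, each copy with its six half-edges. For each edge of $\mathcal G$ and each value, the two ends of the edge supply equally many half-edges with that value. Match some of them so as to form a copy of $\mathcal T_0$, and match the rest arbitrarily. The component containing $\mathcal T_0$ is a finite covering of $\mathcal G$ with compatible local solutions. Its pull-back to $\mathcal T$, and then to $\mathcal S$, is the required solution.
\end{proof}

\subsection{The three-manifold $Y$}
Let $\Gamma<\Lambda_0$ be a torsion-free, orientation-preserving subgroup of finite index, normal in $\hat\Lambda$, and set $Y=\matH^3/\Gamma$. By residual finiteness we may assume that the closed stars of $\tilde T$ embed in $Y$, and that $\ell(\Gamma)=L\matZ$ with $L\geq4$ even.

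We get a triangulation $T$ of $Y$, with vertex set $V$ and heights in $\matZ/L\matZ$. The level surfaces $F_k$, with their dual graphs $G_k$, are fibres of a fibration of $Y$ over the circle. We orient $Y$, and we orient the fibres coherently.

\begin{prop}\label{signs}
We can choose $\Gamma$ so that the following holds for both $\varsigma=\pm1$. Each level edge $e$ of $T$ can be given an orientation and a set $J_e\subset V$ such that:
\begin{enumerate}
\item $J_e$ contains the ends of $e$, and no vertex of the link of $e$ whose height differs from that of $e$.
\item If a node has level edges $u\to v$ and $u'\to v'$, then $V=J_{uv}\sqcup J_{u'v'}$ and the orientation $(u,v,u',v')$ has sign $\varsigma$.
\item Every level triangle is of one of two kinds.
\begin{itemize}
\item \emph{Symmetric}: each element of $V$ lies in an even number of the three sets $J_e$, and an even number of sides are oriented against the boundary orientation.
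\item \emph{Pointed}: its vertices can be named $u,v,w$ so that $J_{wu}=J_{wv}$, $w\notin J_{uv}$, and the sides $wu$, $wv$ both start or both end at the \emph{tip} $w$.
\end{itemize}
\end{enumerate}
\end{prop}
\begin{proof}
\emph{The sets.} For each stack $S$ in $Y$ we look for a partition $V=J_S^-\sqcup J_S^+$. We will put $J_e=J_S^-$ for its lower edges and $J_e=J_S^+$ for its upper edges. If $S$ has index $i$, we require
\begin{equation}\label{require}
\begin{aligned}
J_S^-&\supset S^-\cup\{wa_{i+1},\ wb_i\ :\ w\in S^+\text{ white}\},\\
J_S^+&\supset S^+\cup\{wd_i,\ wc_i\ :\ w\in S^-\text{ white}\}.
\end{aligned}
\end{equation}
This implies (1). Indeed, by \eqref{nodes} the higher vertices in the link of a lower edge in \eqref{reference} lie in $S^+$, and the only lower one is $ud_i$. Likewise the lower vertices in the link of an upper edge lie in $S^-$, and the only higher one is $ua_{i+1}$. The condition on sets in (2) is automatic.

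The triangles in the first row of \eqref{triangles} will be pointed, with tips $wb_i$ and $wc_i$ respectively. The two sides at the tip are both lower or both upper edges of one stack, and \eqref{require} keeps the tip out of the set of the third side.

The triangles in the second row will be symmetric. Fix a vertex $u$, and put $m(S)=1$ if $u\in J_S^+$ and $m(S)=0$ otherwise. We work first in $\matH^3$, between heights $0$ and $1$. If $w$ is white of height $0$, the sides of $\{wa_0,wa_1,wa_2\}$ are upper edges of the three stacks through $w$. If $w$ is white of height $1$, the sides of $\{wd_0,wd_1,wd_2\}$ are lower edges of the three stacks through $w$. So the condition on sets for these triangles is \eqref{system} with $(\delta_0,\delta_1)=(0,1)$.

The requirements \eqref{require} prescribe the following values of $m$, and no others.
\begin{itemize}
\item If $\ell(u)=0$, then $m=0$ on the triple of $u$. If $u$ is black, also $m=1$ on the stack of index $i$ through $uc_i$, for each $i$. Note that $uc_i$ lies on the stack of index $i-1$ through $u$.
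\item If $\ell(u)=1$, then $m=1$ on the triple of $u$. If $u$ is black, also $m=0$ on the stack of index $i$ through $ub_i$, for each $i$. Note that $ub_i$ lies on the stack of index $i-1$ through $u$.
\item If $\ell(u)=-1$ and $u$ is black, then $m=1$ on the stack of index $i$ through $ua_i$. These three stacks form the triple of the white vertex of height $1$ opposite to $u$ in the cube spanned by $a_0,a_1,a_2$.
\item If $\ell(u)=2$ and $u$ is black, then $m=0$ on the stack of index $i$ through $ud_{i+1}$. These three stacks form the triple of the white vertex of height $0$ opposite to $u$ in the cube spanned by $d_0,d_1,d_2$.
\end{itemize}
In each case Lemma \ref{periodic} gives a periodic solution. Choose one for a representative of each of the finitely many $\Phi$-orbits of such vertices $u$. Choose also one periodic solution for each of the four pairs $(\delta_0,\delta_1)$. All of these are invariant under a characteristic subgroup $\Phi'$ of finite index in $\hat\Phi$. Since $\hat\Lambda/\Phi'$ is virtually cyclic, we can choose $\Gamma$ with $\Gamma\cap\Phi\subset\Phi'$.

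Now lift each element of $V$ to a vertex $u$. Translating our solutions by $\Lambda_0$, we obtain a $\Phi'$-invariant solution with the values prescribed by $u$ between heights $k$ and $k+1$, for $\ell(u)-2\leq k\leq\ell(u)+L-3$. This range contains every $k$ for which $u$ prescribes a value, and each residue modulo $L$ once. So the solutions descend to $Y$, where they define the partitions.

\emph{The orientations.} Start with the $\Phi$-invariant orientations \eqref{reference}. By \eqref{nodes}, all the nodes between heights $k$ and $k+1$ have the same sign. If this is not $\varsigma$, reverse the upper edges of all the stacks between these heights. Now the nodes and the pointed triangles are as required, and they remain so if we reverse all the edges of any set of stacks. The parity condition on the symmetric triangles says that the indicator function of this set solves \eqref{system} for some $(\delta_0,\delta_1)$. We have such a solution in $Y$.
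\end{proof}

We fix $\Gamma$ as in the proposition. The sum of the non-level edges of $T$, oriented upwards, is a $1$-cycle by Lemma \ref{links}. Let $\zeta\in H_1(Y;\matR)$ be its class.

\begin{lemma}\label{invariance}
The element $\tau$ induces an orientation-preserving isometry of $Y$ that fixes $\ell\in H^1(Y;\matR)$ and $\zeta$.
\end{lemma}
\begin{proof}
It normalises $\Gamma$, and it fixes $\ell$ because $\ell$ extends to $\hat\Lambda$. It acts on the fibre group $\Gamma\cap\Phi$ preserving orientation, so it fixes the class of the fibre. This class is Poincar\'e dual to a multiple of $\ell$, so $\tau$ preserves the orientation of $Y$.

The class $\zeta$ is $\Lambda_0$-invariant. The space of $\Lambda_0$-invariant classes is isomorphic to $H_1(\Lambda_0;\matR)$, which is a line because $\Phi$ is generated by torsion elements. It contains the space of $\hat\Lambda$-invariant classes, which is isomorphic to $H_1(\hat\Lambda;\matR)\neq0$. So the two spaces coincide.
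\end{proof}

\subsection{The hyperbolic block}
Write $\matR^{4,1}=\matR^{3,1}\oplus\matR\nu$, where $\nu$ is a unit normal vector. For each vertex $v$ set
$$n_v=v+\mu_v\nu,\qquad \mu_v=\begin{cases}\phi^{1/2}&\text{if $v$ is white},\\ \phi^{3/2}&\text{if $v$ is black}.\end{cases}$$
These vectors are spacelike, and $\langle n_u,n_v\rangle=\mu_u\mu_v-\cosh\dist(u,v)$. By \eqref{distances} and the estimate following it, this product is zero if $uv$ is an edge of $\tilde T$, and non-positive for all $u\neq v$. Let
$$\tilde Q=\{x\in\matH^4\ :\ \langle x,\nu\rangle\geq0,\ \langle x,n_v\rangle\leq0\text{ for all }v\}.$$

\begin{lemma}
The polyhedron $\tilde Q$ is the region between $\matH^3$ and the graph of a positive function on $\matH^3$. It is right-angled, and its upper boundary is a cell complex dual to $\tilde T$.
\end{lemma}
\begin{proof}
The point at distance $r\geq0$ above $y\in\matH^3$ lies in $\tilde Q$ if and only if $\tanh r\leq\cosh\dist(y,v)/\mu_v$ for all $v$. In particular the hyperplanes $n_v^\perp$ form a locally finite family disjoint from $\matH^3$.

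Let $\sigma$ be a simplex of $\tilde T$ and $y\in\matH^3$. Since the $n_v$ with $v\in\sigma$ are orthogonal and $\langle y,n_v\rangle<0$, the projection of $y$ to $\bigcap_{v\in\sigma}n_v^\perp$ is $y$ plus a positive combination of them. It has negative product with every other $n_u$. So $\sigma$ determines a face of $\tilde Q$, whose codimension is the number of vertices of $\sigma$.

The tetrahedra thus give right-angled simple vertices. An edge of $\tilde Q$ leaving such a vertex corresponds to a triangle, so it ends at another such vertex. It follows that every upper facet is compact and has no other vertices. The upper boundary then projects onto an open and closed subset of $\matH^3$.
\end{proof}

The quotient $Q=\tilde Q/\Gamma$ is homeomorphic to $Y\times[0,1]$, and its upper facets are indexed by $V$. We give them independent colours, as in \cite{Dav, Ves}. That is, we take a copy $Q_\sigma$ for each $\sigma\in\{\pm1\}^V$, and we glue $Q_\sigma$ to $Q_{\sigma'}$ along the facet $v$ when $\sigma$ and $\sigma'$ differ only at $v$.

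The result is a compact connected orientable hyperbolic four-manifold $N$, the \emph{block}. Its boundary is totally geodesic and consists of one copy of $Y$ for each $\sigma$. We call this copy \emph{positive} or \emph{negative} according to the sign of $\prod_v\sigma_v$. The two kinds inherit opposite orientations from $N$.

\section{The symplectic structure}\label{symplectic}

This section is devoted to the following statement.

\begin{prop}\label{sympblock}
There are a closed $1$-form $\alpha$ and a closed $2$-form $\beta$ on $Y$, with $\alpha\wedge\beta$ nowhere zero and with $\tau$-invariant cohomology classes, such that $N$ has a symplectic form equal to $\beta+\alpha\wedge dr$ on a collar of each boundary component. The collar coordinate $r$ is non-negative for the components of one sign, and non-positive for the others.
\end{prop}

We first describe $N$ as a branched covering of a surface bundle. In the language of \cite{LM}, we merge all the facets of equal height. We use explicit equations because we need the precise form of the singularities.

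\subsection{The branched covering}

\subsubsection{Area forms on the fibres}
Make each triangle of $F_k$ Euclidean and equilateral with side $1$, so that $P_v$ is the Voronoi cell of $v$. Let $g_v\colon F_k\to\matR$ be a smooth non-increasing function of the distance $\rho$ from $v$, which is constant near $v$, equals $1-\rho^2$ for $0.4\leq\rho\leq0.6$, and vanishes for $\rho\geq0.7$. Then $P_v=\{g_v=\max_ug_u\}$, and $g_u-g_v$ is a non-constant affine function near a common edge of $P_u$ and $P_v$.

The layers of $Y$ are glued by orientation-preserving maps $\varphi_k\colon F_k\to F_{k+1}$. We take them to be diffeomorphisms such that $\varphi_k(G_k)$ crosses $G_{k+1}$ transversely. We claim that we can also find area forms $\omega_k$ with $\varphi_k^*\omega_{k+1}=\omega_k$ such that each region of $G_k\cup\varphi_k^{-1}(G_{k+1})$ has area $1$, and
\begin{equation}\label{darboux}
\omega_k=\tfrac14\,d(g_w-g_u)\wedge d(g_w-g_v)
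\end{equation}
near the centre of each positively oriented triangle $(u,v,w)$.

First choose $\omega_k$ with the right areas, so that both $\omega_k$ and $(\varphi_k)_*\omega_k$ have the form \eqref{darboux} near the centres of the triangles. The forms $(\varphi_k)_*\omega_k$ and $\omega_{k+1}$ agree near the vertices of $G_{k+1}$. They give the same area to each polygon $P_v$, because $v$ has as many higher as lower neighbours. So their difference has a primitive that vanishes near these vertices and restricts to zero on the edges. Moser's argument gives an isotopy from one form to the other, which preserves $G_{k+1}$ and is stationary near its vertices. Composing $\varphi_k$ with it proves the claim.

By the uniqueness of smooth structures in dimension three, we may identify the resulting smooth mapping torus with $Y$, in the given homotopy class. Let $\alpha$ be the differential of the projection to $\matR/L\matZ$, and let $\beta$ be the closed form given by the $\omega_k$. Then $[\alpha]=\ell$. The integral of $\beta$ on the face dual to an edge of $T$ is $0$ if the edge is level and $1$ otherwise, so $[\beta]$ is Poincar\'e dual to $\pm\zeta$. Both classes are $\tau$-invariant by Lemma \ref{invariance}.

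\subsubsection{The base}
Take a hyperbolic annulus bounded by a closed geodesic and by a right-angled polygonal curve with $L$ sides. Map it to $\matR/L\matZ$ by a homotopy equivalence that sends the $k$-th side to $[k-\frac12,k+\frac12]$ and has constant speed on the closed geodesic. Doubling along the even sides and then along the odd ones, we get an oriented surface $\Sigma$ with two commuting reflections and a map $s\colon\Sigma\to\matR/L\matZ$. The $k$-th side gives a closed geodesic $\gamma_k$ in $\Sigma_k=\{|s-k|<1\}$.

For $j=0,1$ choose a smooth function $t_j\colon\Sigma\to(-1,1)$ that vanishes exactly on the $\gamma_k$ with $k\equiv j\pmod 2$ and is non-negative on the original annulus. We take it odd under the reflection in these curves, even under the other reflection, and equal to the hyperbolic sine of the signed distance near them. The area form is then $\omega_\Sigma=dt_j\wedge d\theta$ near $\gamma_k$, for an angular coordinate $\theta$.

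Glue the products $F_k\times\Sigma_k$ by the maps $\varphi_k$. We obtain a surface bundle $X\to\Sigma$ with a symplectic form $\omega_X=\omega_k+\omega_\Sigma$, which equals $\beta+\alpha\wedge dr$ near the boundary. We extend each $g_v$ to $X$, by multiplying it with a reflection-invariant cut-off function that is supported in $\Sigma_k$ and equals $1$ near $\gamma_k$.

\subsubsection{The covering}
Write $V=V_0\sqcup V_1$ according to the parity of the height. Fix a small $\delta>0$ and a smooth function $\psi$ with $\psi(t)=t$ for $t\leq\delta/2$, $\psi'(t)>0$ for $t<\delta$, and $\psi(t)=1$ for $t\geq\delta$. Let $W\subset X\times\matR^2\times\matR^V$ be the set of points $(b,r_0,r_1,x)$ with
$$x_v^2=\psi\big(r_j-g_v(b)\big)\quad(v\in V_j),\qquad \prod_{v\in V_j}x_v=t_j(b),\qquad j=0,1.$$
Let $f\colon W\to X$ be the projection.

The product of the $\psi(r_j-g_v(b))$ vanishes at $r_j=\max_{V_j}g_v(b)$, and then increases strictly until it reaches $1$. Since $|t_j|<1$, the point $b$ determines $r_j$ and all the $|x_v|$ with $v\in V_j$, smoothly so where $t_j\neq0$. If $v$ has height $k$, then $x_v=0$ exactly over $P_v\times\gamma_k$. Hence the coordinates that vanish at a point of $W$ span a simplex of $T$.

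Let $I_j\subset V_j$ index those of parity $j$. If $I_j$ is non-empty, the equations of parity $j$ reduce near the point to
\begin{equation}\label{local}
x_v^2=r_j-g_v\quad(v\in I_j),\qquad t_j=\kappa_j\prod_{v\in I_j}x_v,
\end{equation}
where $\kappa_j$ is a non-vanishing smooth function of $r_j$ and of the fibre coordinates. The vanishing $t_j$, together with $|I_j|-1$ independent differences $g_u-g_v$ for each of them, are part of a coordinate system on $X$. Equations \eqref{local} express these coordinates in terms of the $x_v$. So $W$ is a smooth manifold, and the $x_v$ with $v\in I_0\cup I_1$, together with the remaining coordinates of $X$, form a chart.

For a level edge $e=uv$, let $D_e$ be the closed surface $\{x_u=x_v=0\}$. Let $D$ be the union of these surfaces. Outside $D$ the map $f$ is a local diffeomorphism, and we use it to orient $W$. The surfaces $D_e$ meet in two ways:
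\begin{itemize}
\item three at a time along the \emph{triple circles}, which come from level triangles;
\item two at a time at isolated points, which come from the nodes of $T$ and which we also call \emph{nodes}.
\end{itemize}
The triple circles and the nodes are all disjoint. We take $\delta$ so small that near them $\kappa_j=\pm1$ whenever $|I_j|\geq2$.

\begin{lemma}\label{diffeo}
There is a diffeomorphism $W\to N$ that restricts to the identity of $Y$ on each boundary component.
\end{lemma}
\begin{proof}
Changing the sign of one coordinate $x_v$, and reflecting $\Sigma$ accordingly, is a reflection of $W$. So $W$ is obtained from the manifold with corners $W_+=\{x_v\geq0\text{ for all }v\}$ in the way $N$ is obtained from $Q$. The map $f$ sends $W_+$ homeomorphically onto the part of $X$ over the original annulus, and it sends the upper facets onto the prisms dual to the vertices of $T$.

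Rounding the corners of $W_+$ gives $\{\prod x_v\geq\varepsilon\}\subset W_+$. This is sent diffeomorphically by $f$ to the part of $X$ over a smaller annulus, which is $Y\times[0,1]$. Rounding the corners of $Q$ also gives $Y\times[0,1]$, because the geodesics normal to $Y$ are transverse to the upper facets.

Triangulate $W_+$ and $Q$ smoothly, with the faces as subcomplexes. Both are then PL products. Their upper faces are balls of dimension at most three, hence PL balls. Coning inductively, we get a PL homeomorphism between the upper boundaries that respects the faces, and we extend it as a product. This yields a PL homeomorphism $W\to N$ that is homotopic to the identity of $Y$ on each boundary component.

In dimension four a PL homeomorphism can be deformed to a diffeomorphism \cite{HM, Cer}. Finally, homotopic diffeomorphisms of the Haken manifold $Y$ are smoothly isotopic \cite{Wal, Cer}, so we can correct the map in a collar.
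\end{proof}

\subsection{The pulled-back form}
The closed form $\omega_0=f^*\omega_X$ is symplectic outside $D$, and it has the shape required by Proposition \ref{sympblock} near the boundary. We describe it near $D$.

\subsubsection{Triple circles}
Let $(u,v,w)$ be a positively oriented level triangle. Near a corresponding triple circle we have coordinates $(x,y,z)=(x_u,x_v,x_w)$ and $\theta$. For a function $h(x,y,z)$ set
$$\Omega_h=dh\wedge d\theta+*dh,$$
where $*$ is the Hodge star of $\matR^3$. This form is closed if $h$ is harmonic, and
$$\Omega_h\wedge\Omega_{h'}=2\,\langle\nabla h,\nabla h'\rangle\,dx\wedge dy\wedge dz\wedge d\theta.$$
By \eqref{darboux} and \eqref{local}, after replacing $\theta$ with $-\theta$ if necessary,
$$\omega_0=\tfrac14\,d(x^2-z^2)\wedge d(y^2-z^2)+d(xyz)\wedge d\theta=\Omega_{xyz}.$$

\begin{lemma}\label{nocritical}
Let $\epsilon_i=\pm1$, and let $h$ be one of the harmonic functions
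$$\epsilon_1x+\epsilon_2y+\epsilon_3z\quad\text{with }\epsilon_1\epsilon_2\epsilon_3=1,\qquad\text{or}\qquad \epsilon_1z+\tfrac12\epsilon_2(y^2-x^2).$$
Then $xyz+\varepsilon h$ has no critical point, for any $\varepsilon>0$.
\end{lemma}
\begin{proof}
In the first case, multiplying the three equations for a critical point gives $(xyz)^2=-\varepsilon^3$. In the second case, the equations $yz=\varepsilon\epsilon_2x$ and $xz=-\varepsilon\epsilon_2y$ imply $x^2+y^2=0$, and then the $z$-derivative is $\varepsilon\epsilon_1\neq0$.
\end{proof}

\subsubsection{Nodes}
Consider a node with level edges $uv$ and $u'v'$. Near its image, $\omega_k$ is a multiple of $d(g_u-g_v)\wedge d(g_{u'}-g_{v'})$ and $\omega_\Sigma$ is a multiple of $dt_0\wedge dt_1$. By \eqref{local}, in each product one factor depends only on $x_u,x_v$ and the other only on $x_{u'},x_{v'}$. So near the node
\begin{equation}\label{orthogonal}
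\omega_0\wedge dx_u\wedge dx_v=\omega_0\wedge dx_{u'}\wedge dx_{v'}=0.
\end{equation}

\subsubsection{Simple points}
Near any other point of $D_{uv}$, put $(x,y)=(x_u,x_v)$ and write $\omega_k=d(g_v-g_u)\wedge\lambda$. Then $dx,dy,\lambda,d\theta$ is a coframe of $W$, and
\begin{equation}\label{simple}
\omega_0=d(x^2-y^2)\wedge\lambda+d(\kappa xy)\wedge d\theta=x\,\Theta_1+y\,\Theta_2+O(x^2+y^2),
\end{equation}
where
$$\Theta_1=2\,dx\wedge\lambda+\kappa\,dy\wedge d\theta,\qquad \Theta_2=-2\,dy\wedge\lambda+\kappa\,dx\wedge d\theta.$$
We have $\Theta_1\wedge\Theta_2=0$ and $\Theta_1^2=\Theta_2^2\neq0$. The squares are positive because $\omega_0^2>0$ outside $D$. Both forms restrict to zero on $D_{uv}$, and both have zero product with $dx\wedge dy$.

\subsection{The perturbation}
We now perturb $\omega_0$ by a closed form that is positive on $D$. In the absence of triple circles this is the method of Gompf \cite{Gom} and Auroux \cite{Aur}, as used in \cite{LM}.

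\subsubsection{A closed form supported near $D$}
Declare a tetrahedron $(v_1,\ldots,v_4)$ positive if $dx_{v_1}\wedge\cdots\wedge dx_{v_4}>0$ at the corresponding corner of $W_+$. This is a coherent orientation of $T$. Apply Proposition \ref{signs}, with $\varsigma$ chosen so that the nodes are positive in this sense.

Let $\xi_v=\xi(x_v)$, where $\xi$ is smooth, odd and non-decreasing, equal to the identity near $0$ and to $\pm1$ outside a very small interval. Then a product of forms $d\xi_v$ vanishes unless its indices span a simplex, and it is supported near the corresponding stratum. For a level edge $e$ oriented from $u$ to $v$, set
$$\eta_e=\Big(\prod_{w\in J_e\setminus\{u,v\}}\xi_w\Big)\,d\xi_u\wedge d\xi_v,\qquad\text{and let}\qquad \eta=\sum_e\eta_e.$$

A \emph{sheet} is a component of the complement of the triple circles in some $D_e$. By Proposition \ref{signs}(1), $\eta_e$ is a non-zero multiple of $dx_u\wedge dx_v$ at every point of a sheet of $D_e$. We orient the sheet by declaring a $2$-form positive on it when its product with $\eta_e$ is positive.

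\begin{lemma}\label{eta}
The form $\eta$ is closed and has positive integral on every sheet. Near a node, $\eta^2>0$ and $\omega_0\wedge\eta=0$. Near a triple circle, $\eta=*dh$ with $h$ as in Lemma \ref{nocritical}, up to a cyclic permutation of $x,y,z$.
\end{lemma}
\begin{proof}
A non-zero term of $d\eta_e$ comes from a vertex of $J_e$ in the link of $e$. By (1), this vertex spans a level triangle with $e$. In a symmetric triangle each vertex lies in the sets of the two adjacent sides, hence not in that of the opposite side, and there is no such term. In a pointed triangle with tip $w$ there are two. They cancel, because with $J=J_{wu}=J_{wv}$ we have
\begin{equation}\label{pointed}
\eta_{wu}+\eta_{wv}=\pm\Big(\prod_{w'\in J\setminus\{u,v,w\}}\xi_{w'}\Big)\,d\xi_w\wedge d(\xi_u\xi_v).
\end{equation}
So $\eta$ is closed.

Suppose that $e=uv$ and $e'=u'v'$ span a node. By (2),
$$\eta_e\wedge\eta_{e'}=\Big(\prod_{w\neq u,v,u',v'}\xi_w\Big)\,d\xi_u\wedge d\xi_v\wedge d\xi_{u'}\wedge d\xi_{v'}.$$
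This is positive at the node that lies in $W_+$. Each reflection of $W$ reverses both this form and the orientation. So the form is non-negative everywhere, and positive at every point of $D_e\cap D_{e'}$. Near such a point $\eta=\eta_e+\eta_{e'}$, so $\eta^2>0$, and $\omega_0\wedge\eta=0$ by \eqref{orthogonal}.

On $D_e$, the only terms of $\eta$ with non-zero restriction are the $\eta_{e'}$ such that $e$ and $e'$ span a node. So $\eta$ is non-negative on each sheet, and positive at its nodes. Every sheet contains a node, because every level edge lies in one.

Near a triple circle only the three sides of the triangle contribute to $\eta$. By (1), all the factors $\xi_{w'}$ that occur in these terms with $w'$ outside the triangle are constantly $\pm1$ there. For a symmetric triangle we get
$$\eta=\epsilon_1\,dy\wedge dz+\epsilon_2\,dz\wedge dx+\epsilon_3\,dx\wedge dy,$$
and the two parity conditions give $\epsilon_1\epsilon_2\epsilon_3=1$. For a pointed triangle, \eqref{pointed} gives
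$$\eta=\epsilon_1\,dx\wedge dy+\epsilon_2\,dz\wedge d(xy)=*d\big(\epsilon_1z+\tfrac12\epsilon_2(y^2-x^2)\big).$$
These are the two cases of Lemma \ref{nocritical}.
\end{proof}

\subsubsection{Proof of Proposition \ref{sympblock}}
We modify $\eta$ three times by exact forms supported near $D$ and away from the nodes, keeping its name.

First, near each triple circle add $d(\rho\,h\,d\theta)$, where $\rho$ is a cut-off function equal to $1$ near the circle. Now $\eta=\Omega_h$ near the circle. The integrals on the sheets have not changed, by Stokes' theorem, because $h$ vanishes on the circle. Moreover, $\eta$ is positive on the sheets near the circle. For instance, on $\{y=z=0\}$ it restricts to $h_x\,dx\wedge d\theta$, while $\eta_{vw}=h_x\,dy\wedge dz$.

Second, consider a sheet with its nodes removed. This is a connected oriented surface on which $\eta$ has positive integral and is positive outside a compact set. So $\eta$ differs from an area form by the differential of a compactly supported $1$-form. Extend this $1$-form to $W$, with support disjoint from the rest of $D$, and add its differential. Now $\eta$ is positive on every sheet.

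Third, call a simple point of $D$ \emph{good} if the Gram matrix of $\Theta_1,\Theta_2,\eta$ for the wedge product is positive definite there. The points near a node are good, since $\eta^2>0$ and $\Theta_i\wedge\eta=0$. The points near a triple circle are good too: the three forms are self-dual for the flat metric, and they are independent because only $\eta$ is non-zero on the sheet. So in each sheet the simple points that are not good form a compact set.

Order $x,y$ so that $dx\wedge dy$ is a positive multiple of $\eta_e$ on the sheet. Add $K\,d(\rho\,x\,dy)$, where $\rho\geq0$ is positive on this compact set, and its support meets $D$ only in simple points of the sheet. Along $D$ the new term equals $K\rho\,dx\wedge dy$. The only entry of the Gram matrix that changes is $\eta^2$, which increases by $2K\rho\,\eta\wedge dx\wedge dy$. Since $\eta\wedge dx\wedge dy>0$, all simple points are good when $K$ is large.

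We claim that $\omega=\omega_0+\varepsilon\eta$ is symplectic for small $\varepsilon>0$. On a fixed neighbourhood of the triple circles we have $\omega=\Omega_{xyz+\varepsilon h}$, which is non-degenerate by Lemma \ref{nocritical}. On a fixed neighbourhood of the nodes we have $\omega^2=\omega_0^2+\varepsilon^2\eta^2>0$. The rest of $D$ is a compact set of good points. Near it \eqref{simple} gives, with respect to a fixed volume form,
$$\omega^2\geq c\,(x^2+y^2+\varepsilon^2)-c'\,(x^2+y^2+\varepsilon^2)^{3/2}$$
for some constants $c,c'>0$. So $\omega^2>0$ on a fixed neighbourhood of $D$ for all small $\varepsilon>0$. On the complement of this neighbourhood $\omega_0$ is symplectic, and the claim follows by compactness.

Near the boundary $\omega=\omega_0$. We transport $\omega$ to $N$ by Lemma \ref{diffeo}. \qed

\section{Commensurability classes}\label{count}

\subsection{Gluing blocks}
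Take finitely many copies of $N$, and match the positive boundary components with the negative ones. Glue each pair either by the identity of $Y$ or by $\tau$; in the second case we call the resulting hypersurface a \emph{twisted wall}. If the result is connected we call it an \emph{assembly}. It is a closed orientable hyperbolic four-manifold.

\begin{prop}\label{assembly}
Every assembly is symplectic for both orientations.
\end{prop}
\begin{proof}
Give each block the form of Proposition \ref{sympblock}. These forms match along the walls glued by the identity.

Cohomologous non-singular closed $1$-forms on a closed three-manifold are isotopic \cite{LB}. So $\tau$ is isotopic to a diffeomorphism $\tau'$ with $\tau'^*\alpha=\alpha$. Write $\tau'^*\beta=\beta+d\lambda$. On $Y\times[0,1]$ consider
$$\beta+d\big(\rho(r)\lambda\big)+K\,\alpha\wedge dr,$$
where $\rho\colon[0,1]\to[0,1]$ equals $0$ near $0$ and $1$ near $1$. Its square is
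$$2K\big((1-\rho)\beta+\rho\,\tau'^*\beta\big)\wedge\alpha\wedge dr$$
plus a term independent of $K$. Since $\tau'$ preserves the orientation, the form is symplectic for large $K$. It equals $\beta+K\alpha\wedge dr$ near one end, and the pull-back of this form by $\tau'$ near the other. The same applies to $\tau^{-1}$. Inserting such a cylinder at each twisted wall gives a symplectic form, and does not change the diffeomorphism type.

A reflection of $N$ reverses its orientation, and exchanges positive and negative boundary components by the identity of $Y$. Pulling back the form on every block by this reflection and repeating the construction, we get the other orientation.
\end{proof}

\subsection{Recognising the twisted walls}
The next argument adapts those of \cite{GPS} and \cite[Section 3]{GL}. In those papers the pieces come from incommensurable lattices. Here all the pieces are the same, and it is the gluing map that is not defined over $\matK$. The effect of such maps on trace fields was studied by Mila \cite{Mil}.

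\begin{prop}\label{walls}
If a closed hyperbolic manifold isometrically covers two assemblies, the preimages of their twisted walls coincide. An assembly with a twisted wall is non-arithmetic.
\end{prop}
\begin{proof}
The $\matK$-form $E=E_0\oplus\matK\phi^{1/2}\nu$ of $\matR^{4,1}$ contains all the $n_v$, and the scalar product takes values in $\matK$ on it. So $E$ is preserved by $\Gamma$ and by the reflections in all the facets of $\tilde Q$, including $\matH^3$. In particular it is preserved by $\pi_1(N)$.

An assembly induces a tiling of $\matH^4$ by copies $\mathcal B=g\tilde N$ of the universal covering of $N$. Each tile is a convex set bounded by disjoint hyperplanes. It carries the $\matK$-form $E_{\mathcal B}=gE$, which is preserved by the deck transformations that stabilise it. Tiles that meet along an untwisted wall carry the same form. Tiles that meet along a twisted wall carry, up to a common isometry, the forms $E$ and $\tau(E_0)\oplus\matK\phi^{1/2}\nu$. These are not proportional: intersecting with $\matR\nu$ shows that the factor would lie in $\matK$, contradicting Proposition \ref{hidden}.

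So the twisted walls are exactly where the proportionality class of $E_{\mathcal B}$ jumps. For the first assertion it therefore suffices to prove the following. If two such tilings are invariant under a common cocompact lattice of deck transformations, and tiles $\mathcal B,\mathcal B'$ of the two tilings have overlapping interiors, then $E_{\mathcal B}$ and $E_{\mathcal B'}$ are proportional.

The subgroup $H$ of the lattice that preserves both tiles acts cocompactly on $\mathcal B\cap\mathcal B'$. A point of this convex set lies on at most two of its bounding hyperplanes, so it is not an extreme point. Hence $\mathcal B\cap\mathcal B'$ is the convex hull of its ideal boundary, which is the limit set of $H$. In particular the limit set spans $\matR^{4,1}$.

If $U$ is an $H$-invariant subspace, then $U$ or $U^\perp$ contains a non-zero vector that is not spacelike, and hence contains the limit set. So $H$ acts irreducibly. As the dimension is odd, it acts absolutely irreducibly. By Burnside's theorem, the $\matK$-span of $H$ equals both $\End_\matK(E_{\mathcal B})$ and $\End_\matK(E_{\mathcal B'})$. The image of a rank one element of this algebra is a line containing non-zero vectors $e\in E_{\mathcal B}$ and $te\in E_{\mathcal B'}$. Applying the algebra to them gives $E_{\mathcal B'}=tE_{\mathcal B}$.

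Finally, the first assertion shows that the commensurator of the fundamental group preserves the union of the twisted walls in $\matH^4$. If this locally finite family of hyperplanes is non-empty, the commensurator is not dense. The commensurator of an arithmetic lattice is dense \cite{Bor}.
\end{proof}

\subsection{Conclusion of the proof of the main Theorem}
The block $N$ has $m=2^{|V|-1}\geq3$ boundary components of each sign. For $j=1,2,3$, let $N_j$ be a chain of $j$ blocks, in which all the negative components of each block are glued by the identity to the positive components of the next. Then $N_j$ also has $m$ boundary components of each sign. We call it a \emph{piece of type $j$}. The type is determined by the ratio of the volume to the volume of the boundary, and this ratio does not change in finite coverings.

Let $\pi$ be a permutation of $\{1,\ldots,k\}$. Take a piece $U_0$ of type $2$, pieces $U_1,\ldots,U_{2k}$ of type $1$, and pieces $R_1,\ldots,R_k$ of type $3$. Join $U_i$ to $U_{i+1}$ for $0\leq i<2k$, and join $R_i$ to both $U_i$ and $U_{k+\pi(i)}$. Here joining two pieces means gluing by $\tau$ a positive component of each to a negative component of the other. Every piece is left with equally many free components of the two signs, and we glue these to one another by $\tau$.

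We obtain an assembly $M_\pi$ made of $5k+2$ blocks. It is symplectic for both orientations by Proposition \ref{assembly}, and non-arithmetic by Proposition \ref{walls}.

The permutation $\pi$ can be recovered from any finite covering of $M_\pi$, given the preimage of the twisted walls. Cut the covering along this preimage, and read off the type of each component from its volume ratio. To a component of type $1$ assign the least number of walls that one must cross to reach a component of type $2$ without entering one of type $3$. Since paths both project and lift, this number is $i$ for the components over $U_i$. The components of type $1$ adjacent to a component over $R_i$ carry exactly the numbers $i$ and $k+\pi(i)$. This determines $\pi$.

By Proposition \ref{walls}, the $k!$ manifolds $M_\pi$ are therefore pairwise incommensurable. They have Euler characteristic $(5k+2)\chi(N)$, where $\chi(N)>0$ is a fixed number. Choosing the largest $k$ with $(5k+2)\chi(N)\leq n$, we get $k!\geq n^{an}$ for all large $n$, with $a=1/(6\chi(N))$. Together with the upper bound of \cite{BGLM}, this proves the Theorem. \qed

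\end{document}
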